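# A short proof of the reflection principle for CR diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merker proved that the reflection function of a smooth CR diffeomorphism between minimal real-analytic hypersurfaces extends holomorphically. He deduced that the diffeomorphism is real-analytic when the target is holomorphically nondegenerate. We give a short proof based on Cauchy's inequalities and the maximum principle on a half-disc. The proof works unchanged in every codimension, and it uses minimality only to extend the map to a wedge.

## 1. Introduction

Let $M,M'\subset\mathbb C^n$ be real-analytic generic submanifolds through $0$, of codimension $d$ and CR dimension $m=n-d\ge 1$. Hypersurfaces are the case $d=1$. Let $h:(M,0)\to(M',0)$ be a CR diffeomorphism.

Let $\rho'$ be a real-analytic defining function of $M'$. Take any holomorphic coordinates $t'=(w',z')\in\mathbb C^m\times\mathbb C^d$ centred at $0$ in which $\partial\rho'/\partial\bar z'(0)$ is invertible. Solving $\rho'=0$ for $\bar z'$, we write $M'$ as
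$$\bar z'=\Theta(\bar w',t'),\qquad \Theta(\lambda,t')=\sum_{\beta\in\mathbb N^m}\lambda^\beta\,\Theta_\beta(t'),$$
where $\Theta$ is holomorphic near $0$ and $\Theta(0)=0$. The *reflection function* of $h$ is
$$\mathcal R_h(t,\lambda,\mu)=\mu-\Theta(\lambda,h(t)),\qquad t\in M,\quad(\lambda,\mu)\in\mathbb C^m\times\mathbb C^d .$$
The manifold $M'$ is *holomorphically nondegenerate* at $0$ if no nonzero germ at $0$ of a holomorphic vector field $\sum_j V_j(t')\,\partial/\partial t'_j$ is tangent to $M'$.

Let $\rho$ be a defining function of $M$. A *wedge* is a set $\mathcal W=\{t\in U:\rho(t)\in\mathcal C\}$, where $U$ is a neighbourhood of $0$ and $\mathcal C\subset\mathbb R^d$ is a nonempty open convex cone. For a hypersurface, each side of $M$ is a wedge. We say that $h$ *extends to a wedge* if it extends continuously to some $\mathcal W\cup(M\cap U)$ and the extension is holomorphic in $\mathcal W$.

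**Theorem.** *Let $h:(M,0)\to(M',0)$ be a $C^\infty$ CR diffeomorphism. Assume that $M$ is minimal at $0$ or, more generally, that $h$ extends to a wedge. Then:*

**(a)** *$\mathcal R_h$ extends holomorphically to a neighbourhood of $0$ in $\mathbb C^n\times\mathbb C^n$.*

**(b)** *If $M'$ is holomorphically nondegenerate at $0$, then $h$ is real-analytic at $0$.*

### Previous results

Lewy [Le] and Pinchuk [Pi] proved (b) for strictly pseudoconvex hypersurfaces. Baouendi, Jacobowitz and Treves [BJT] proved it in any codimension when $M'$ is essentially finite; see [Da] for a generalization. Other results assume that $M'$ is algebraic [BHR, MMZ] or that $n=2$ [EH]. Kossovskiy and Lamel [KL] showed that (b) fails if the extension hypothesis is dropped.

For minimal hypersurfaces, the Theorem is the main result of Merker [M1, Theorem 1.2], published in [M2, Theorems 1.9 and 1.14]. His proof, the only one I know of, occupies §§3–8 of [M2]. It first treats a dense set of points and selects a special point of non-analyticity. It then extends the functions $\Theta_\beta(h)$ along Levi-flat unions of Segre varieties and applies the Hanges–Treves propagation theorem. Finally, it constructs envelopes of holomorphy from families of half-attached Bishop discs, separates three geometric cases, and applies Artin's approximation theorem.

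### What is new

The proof below uses none of these constructions and works directly at the given point. As in [BJT], the Taylor coefficients of $\lambda\mapsto\Theta(\lambda,h)$, taken at a suitable moving centre, extend to the opposite wedge. The difficulty is to bound them there well enough to sum the series.

The new step, Step 3, does this without any nondegeneracy assumption. A coefficient of order $k$ is at most $C^k$ on the edge, and at most $(C/\delta)^k$ at depth $\delta$ in the wedge. The maximum principle then removes the factor $\delta^{-k}$. Both devices in this step are classical in other contexts. The nested Cauchy estimate is familiar from proofs of the Cauchy–Kovalevskaya theorem, and the weight vanishing at the corners of a contour goes back to M. Riesz.

We deduce (b) from (a) by the implicit function theorem, without the theorems of Artin or Malgrange. To my knowledge, the Theorem is new in this generality for $d\ge2$ and for nonminimal $M$. Section 4, which is not needed for the Theorem, extends (a) to $C^1$ maps.

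### Classical facts used

**(F1) Wedge extension.** If $M$ is minimal at $0$, all continuous CR functions on a given neighbourhood of $0$ in $M$ extend to a common wedge ([Tr] for $d=1$, [Tu] in general). If a $C^\infty$ function extends to a wedge, the extension is $C^\infty$ up to the edge in a smaller wedge [BER, Chapter VII]. Merker's proof starts from the same fact.

**(F2) Edge of the wedge** [Ru]. Let $\Gamma\subset\mathbb R^q$ be a nonempty open convex cone. Suppose a function is defined and continuous near $0$ on $\mathbb R^q+i(\Gamma\cup\{0\}\cup-\Gamma)$, and is holomorphic where the imaginary part lies in $\pm\Gamma$. Then it extends holomorphically to a neighbourhood of $0$ in $\mathbb C^q$.

**(F3) Severi–Tomassini** [BER, §1.7]. A real-analytic CR function on a real-analytic generic submanifold is locally the restriction of a holomorphic function.

Throughout, $|\cdot|$ denotes the maximum norm.

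## 2. Proof of (a)

By (F1), we may assume that $h$ is holomorphic in a wedge $\mathcal W$ and smooth up to $M$. Fix $0<r\le1$ such that $\Theta$ is holomorphic and $|\Theta|\le1$ for $|\lambda|,|t'|<2r$.

### Step 1. Coordinates

Let $N=\dim M$, and let $Z:(\mathbb R^N,0)\to(M,0)$ be a real-analytic parametrization. Extend $Z$ holomorphically to small $\xi=x+iy\in\mathbb C^N$.

Since $\rho(Z(x))=0$, we have $\rho(Z(x-iy))=B(x,y)\,y$ with a continuous matrix $B$. The map $B(0,0):\mathbb R^N\to\mathbb R^d$ is onto, because $T_0M+iT_0M=\mathbb C^n$. Choose a vector that it sends into $\mathcal C$. Then $Z(x-iy)\in\mathcal W$ for all small $x$ and all small $y$ in a narrow open cone about that vector. After a real linear change of $\xi$, this cone contains the positive orthant.

Put
$$E=(-4,4)^N,\qquad W^\pm=\{\xi\in\mathbb C^N:\ |\xi|<4,\ \ \pm\operatorname{Im}\xi_l>0\text{ for all }l\}.$$
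We may *rescale*, that is, replace $Z(\xi)$ by $Z(\varepsilon\xi)$ with $\varepsilon>0$ small. From now on we write $h$ for $h\circ Z$, and $h=(g,f)\in\mathbb C^m\times\mathbb C^d$. After rescaling, $h$ is holomorphic on $W^-$, smooth up to $E$, and $|h|<r$. Hence
$$R(\xi,\lambda):=\Theta(\lambda,h(\xi)),\qquad|\lambda|<2r,$$
is holomorphic for $\xi\in W^-$ and continuous up to $E$. Our task is to extend $R$ to the opposite side.

The maps
$$a(\xi)=\overline{g(\bar\xi)},\qquad b(\xi)=\overline{f(\bar\xi)}$$
are holomorphic on $W^+$ and smooth up to $E$. They satisfy $|a|,|b|<r$ and $a(0)=0$. The inclusion $h(M)\subset M'$ says that
$$b=\Theta(a,h)\quad\text{on }E.\tag{1}$$

### Step 2. The Taylor coefficients extend to $W^+$

Let $L_1,\dots,L_m$ be a real-analytic basis of the $(0,1)$ vector fields on $M$. Write them in the coordinates $x$ and extend them to holomorphic vector fields in $\xi$. On $E$ we have $L_jh=0$.

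The matrix $(L_ja_k)(0)$ is invertible. Indeed, its conjugate $(\bar L_jg_k)(0)$ represents the composition of the isomorphisms
$$dh:T_0^{1,0}M\to T_0^{1,0}M'\qquad\text{and}\qquad dw':T_0^{1,0}M'\to\mathbb C^m.$$
After rescaling, we can therefore define vector fields $X_1,\dots,X_m$ on $W^+\cup E$ by $L_j=\sum_k(L_ja_k)X_k$. Their coefficients are holomorphic on $W^+$, smooth up to $E$, and bounded. Write $X_j=\sum_lA_{jl}\,\partial/\partial\xi_l$, and fix a constant $A$ with $\sum_l|A_{jl}|\le A$ for all $j$. By construction,
$$X_ja_k=\delta_{jk},\qquad X_jh=0\qquad\text{on }E.$$

For $\beta\in\mathbb N^m$, set
$$c_\beta=\frac1{\beta!}\,X_1^{\beta_1}\cdots X_m^{\beta_m}\,b .$$
Each $c_\beta$ is holomorphic on $W^+$ and continuous up to $E$. Applying the $X_j$ repeatedly to (1) gives
$$c_\beta=\frac1{\beta!}\,(\partial_\lambda^\beta\Theta)(a,h)\quad\text{on }E.\tag{2}$$
So for $x\in E$, the $c_\beta(x)$ are the Taylor coefficients of $R(x,\cdot)$ at $a(x)$. Taylor's theorem and Cauchy's inequalities give
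$$R(x,\lambda)=\sum_\beta c_\beta(x)\,(\lambda-a(x))^\beta\qquad\text{for }|\lambda-a(x)|<r,\tag{3}$$
and
$$|c_\beta(x)|\le r^{-|\beta|}.\tag{4}$$

### Step 3. A uniform bound

Let $k=|\beta|\ge1$. Suppose that $W^+$ contains the open polydisc with centre $\xi$ and radius $\delta$. By Cauchy's inequality, applying one $X_j$ while decreasing the radius by $\delta/k$ multiplies the supremum norm by at most $Ak/\delta$. We do this $k$ times, starting from $|b|\le1$. Since $k^k/\beta!=\prod_j(k^{\beta_j}/\beta_j!)\le e^{mk}$, we obtain
$$|c_\beta(\xi)|\le\frac1{\beta!}\Big(\frac{Ak}{\delta}\Big)^k\le\Big(\frac{Ae^m}{\delta}\Big)^k.\tag{5}$$

Now fix $x\in(-1,1)^N$ and $v\in(1,2)^N$. On the half-disc $\{\tau\in\mathbb C:|\tau|\le1,\ \operatorname{Im}\tau\ge0\}$, consider
$$F(\tau)=(1-\tau^2)^k\,c_\beta(x+\tau v).$$
This map is continuous, and holomorphic in the interior. We estimate it on the boundary.

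* On the diameter, (4) gives $|F|\le r^{-k}$.
* On the open semicircle, $|1-\tau^2|=2\operatorname{Im}\tau$. The polydisc with centre $x+\tau v$ and radius $\operatorname{Im}\tau$ lies in $W^+$. So (5) gives $|F|\le(2Ae^m)^k$.

By the maximum principle, $|F|\le K^k$ on the half-disc, where $K=\max(1/r,\,2Ae^m)$. At $\tau=i\theta$ with $0\le\theta\le1$, the factor $(1-\tau^2)^k$ is at least $1$. Hence $|c_\beta(x+i\theta v)|\le K^k$.

Let $\Gamma$ be the open convex cone $\{\theta v:\theta>0,\ v\in(1,2)^N\}$. We have proved
$$|c_\beta(\xi)|\le K^{|\beta|}\qquad\text{for }|\xi|<1,\ \ \operatorname{Im}\xi\in\Gamma\cup\{0\}.\tag{6}$$
This also holds for $\beta=0$, since $c_0=b$.

### Step 4. Summation

Let $(\xi,\lambda)$ be near $0$, with $\operatorname{Im}\xi\in\Gamma\cup\{0\}$. Since $a(0)=0$, we have $|\lambda-a(\xi)|\le1/(2K)$. By (6), the series
$$\sum_\beta c_\beta(\xi)\,(\lambda-a(\xi))^\beta$$
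converges uniformly on this set. Its sum is continuous, and is holomorphic where $\operatorname{Im}\xi\in\Gamma$. By (3), it equals $R$ for real $\xi$.

On the other side, $R$ itself is holomorphic where $\operatorname{Im}\xi\in-\Gamma$. By (F2), applied with the cone $\Gamma\times\mathbb R^m$, the map $R$ extends holomorphically to a neighbourhood of $0$ in $\mathbb C^N\times\mathbb C^m$.

Thus the CR map $(t,\lambda)\mapsto\Theta(\lambda,h(t))$ on $M\times\mathbb C^m$ is real-analytic near $0$. By (F3), it extends holomorphically to a neighbourhood of $0$ in $\mathbb C^n\times\mathbb C^m$. This proves (a). ∎

## 3. Proof of (b)

We keep the coordinates of Section 2.

**An analytic equation for $h$.** The differentials of the components of the maps $\Theta_\beta$ have rank $n$ over the field of meromorphic germs at $0\in\mathbb C^n$. Otherwise, linear algebra and clearing denominators would give a nonzero holomorphic vector field $V$ with $V\Theta_\beta=0$ for all $\beta$. This field would annihilate $\bar z'-\Theta(\bar w',t')$, so it would be tangent to $M'$. (This is the easy half of Stanton's criterion; see [BER, Chapter XI].)

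Choose $n$ of these components forming a map $\Phi$ with $J:=\det D\Phi\not\equiv0$. By (a), there is a map $\phi$, holomorphic near $0\in\mathbb C^N$, such that
$$\Phi(h(x))=\phi(x)\qquad\text{for small real }x.\tag{7}$$
Since $M'$ is generic, $J|_{M'}$ is a nonzero real-analytic germ. Since $h$ is a diffeomorphism, $J\circ h$ vanishes at $0$ to a finite order $k\ge0$. Choose $v_0\in\mathbb R^N\setminus\{0\}$ at which its homogeneous Taylor term of degree $k$ is nonzero.

**Solving the equation along rays.** We use the substitution familiar from Hensel's lemma and Tougeron's implicit function theorem. Let $H_j$ be the homogeneous term of degree $j$ in the Taylor series of $h$ at $0$, and put $P=H_0+\dots+H_{2k}$. Then $h-P=O(|x|^{2k+1})$. So for complex $(\tau,v)$ near $(0,v_0)$:

* $\Phi(P(\tau v))-\phi(\tau v)$ is divisible by $\tau^{2k+1}$, by (7).
* $J(P(\tau v))$ is $\tau^k$ times a nonvanishing holomorphic function. Hence the matrix $S(\tau,v)=\tau^k\,D\Phi(P(\tau v))^{-1}$ is holomorphic.

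For $\eta\in\mathbb C^n$, define
$$G(\tau,v,\eta)=\tau^{-2k}\,S(\tau,v)\,\big[\Phi\big(P(\tau v)+\tau^k\eta\big)-\phi(\tau v)\big].$$
By Taylor's formula, the bracket equals
$$\big[\Phi(P(\tau v))-\phi(\tau v)\big]+\tau^kD\Phi(P(\tau v))\,\eta+\tau^{2k}Q(\tau,v,\eta),$$
where $Q$ is holomorphic and $Q=O(|\eta|^2)$. Therefore $G$ is holomorphic near $(0,v_0,0)$, and $G=\eta+O(|\tau|+|\eta|^2)$. By the implicit function theorem, $G=0$ has a unique small solution $\eta(\tau,v)$, and this solution is holomorphic near $(0,v_0)$.

For real $(\tau,v)$ near $(0,v_0)$ with $\tau\ne0$, equation (7) shows that $\tau^{-k}(h-P)(\tau v)$ is a small solution. Consequently
$$h(\tau v)=P(\tau v)+\tau^k\eta(\tau,v)\qquad\text{for real }(\tau,v)\text{ near }(0,v_0).\tag{8}$$

**Conclusion.** The right side of (8) is holomorphic near $(0,v_0)$. Its coefficient of $\tau^j$ is $H_j(v)$ for real $v$, hence also for complex $v$. Cauchy's inequalities give constants $C,s>0$ with $|H_j(v)|\le C^{j+1}$ for all $j$ and all complex $v$ with $|v-v_0|\le s$. For $\xi\in\mathbb C^N$ with $|\xi|\le s$, homogeneity gives
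$$|H_j(\xi)|=\Big|\frac1{2\pi}\int_0^{2\pi}H_j(v_0+e^{i\theta}\xi)\,e^{-ij\theta}\,d\theta\Big|\le C^{j+1}.$$
So $H=\sum_jH_j$ converges to a holomorphic map on a small polydisc $\Delta$ about $0\in\mathbb C^N$.

By (8), $h=H$ at the real points $\tau v$ with $(\tau,v)$ near $(0,v_0)$. These points include a nonempty open subset of $E\cap\Delta$. At a point of this subset, apply (F2) to the map equal to $h-H$ on $W^-$ and to $0$ on $W^+$. It follows that $h-H$ vanishes on a nonempty open subset of the convex set $W^-\cap\Delta$, hence on all of it. By continuity, $h=H$ on $E\cap\Delta$. This proves (b). ∎

## 4. Complement: maps of finite smoothness

In [M1, Theorem 7.12], part (a) is stated for $C^{1,\alpha}$ maps between minimal holomorphically nondegenerate hypersurfaces, and the analyticity of such maps is left open.

**Proposition.** *Part (a) of the Theorem holds for $C^1$ CR diffeomorphisms. Part (b) fails for $C^k$ CR diffeomorphisms for every finite $k\ge 1$, even between minimal hypersurfaces in $\mathbb C^3$.*

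Say that a holomorphic function $u$ on $W^+$ has *boundary value* $u_0\in C(E)$ if $u(x+i\theta v)\to u_0(x)$ as $\theta\downarrow0$, locally uniformly in $(x,v)\in E\times(0,\infty)^N$. We need the following standard fact, and include a proof.

**Lemma.** *If $u$ has boundary value $u_0\in C^1(E)$, then $\partial u/\partial\xi_l$ has boundary value $\partial u_0/\partial x_l$.*

*Proof.* Put $u=u_0$ on $E$. Let $(x,v)$ range over a compact set, and take $\sigma>0$ small. For small real $\varepsilon\neq0$, consider
$$q_\varepsilon=(\sigma^2-\tau^2)^2\ \frac{u(x+\varepsilon e_l+\tau v)-u(x+\tau v)}{\varepsilon},\qquad|\tau|\le\sigma,\ \ \operatorname{Im}\tau\ge0.$$
This function is continuous in $(x,v,\tau)$, and holomorphic in $\tau$ in the open half-disc.

For a small $c>0$, the function $u$ is uniformly bounded on the polydiscs of radius $c\operatorname{Im}\tau$ about the points $x+\varepsilon e_l+\tau v$. By Cauchy's inequality, the difference quotient is $O(1/\operatorname{Im}\tau)$. Hence $q_\varepsilon=O(\operatorname{Im}\tau)$ on the semicircle, uniformly in $\varepsilon,x,v$. It follows that $q_\varepsilon$ converges uniformly there as $\varepsilon\to0$. It also converges uniformly on the diameter, because $u_0\in C^1$.

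By the maximum principle, the convergence is uniform in all of $(x,v,\tau)$. The limit $(\sigma^2-\tau^2)^2\,\partial_lu(x+\tau v)$ is therefore continuous. ∎

*Proof of the Proposition.* Let $h$ be $C^1$ and extend to a wedge. By the Lemma, the first derivatives of $a$ and $b$ are continuous up to $E$ once the cone in Step 1 is narrowed. So the fields $X_j$ can be defined as before, with coefficients that are holomorphic on $W^+$, bounded, and continuous up to $E$.

The right side of (2) is $C^1$ on $E$ for every $\beta$. By the Lemma and induction on $|\beta|$, identity (2) holds in the sense of boundary values. Steps 3 and 4 use the continuity of $c_\beta$ only for $\operatorname{Im}\xi\in\Gamma\cup\{0\}$, so they are unchanged. This proves (a).

For the second assertion, let $q=2k+4$. In coordinates $(w_1,w_2,z)$, put
$$M:\ \operatorname{Im}z=|w_1|^2+|zw_2|^2,\qquad M':\ \operatorname{Im}z=|w_1|^2+|zw_2-w_1^q|^2 .$$
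Both hypersurfaces have nonzero Levi form at $0$, so they are minimal. Both are locally equivalent to the sphere on the dense set $z\ne0$, so they are holomorphically nondegenerate.

On both we have $|w_1|^2\le|z|$. Hence the derivatives of $w_1^q/z$ of order at most $k$ are $O(|z|)$ there, and $w_1^q/z$ extends by zero to a $C^k$ CR function. The map
$$h(w_1,w_2,z)=(w_1,\ w_2+w_1^q/z,\ z)$$
is thus a $C^k$ CR diffeomorphism $(M,0)\to(M',0)$; its inverse is obtained by changing the sign. If $h$ were real-analytic at $0$, then by (F3) $z$ would divide $w_1^q$ in the ring of holomorphic germs, which is false. ∎

## References

[BER] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real Submanifolds in Complex Space and Their Mappings*, Princeton Univ. Press, 1999.

[BHR] M. S. Baouendi, X. Huang, L. P. Rothschild, Regularity of CR mappings between algebraic hypersurfaces, *Invent. Math.* 125 (1996), 13–36.

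[BJT] M. S. Baouendi, H. Jacobowitz, F. Treves, On the analyticity of CR mappings, *Ann. of Math.* 122 (1985), 365–400.

[Da] S. Damour, On the analyticity of smooth CR mappings between real-analytic CR manifolds, *Michigan Math. J.* 49 (2001).

[EH] P. Ebenfelt, X. Huang, On a generalized reflection principle in $\mathbb C^2$, in *Complex Analysis and Geometry*, de Gruyter, 2001.

[KL] I. Kossovskiy, B. Lamel, On the analyticity of CR-diffeomorphisms, *Amer. J. Math.* 140 (2018), 139–188.

[Le] H. Lewy, On the boundary behavior of holomorphic mappings, *Accad. Naz. Lincei* 35 (1977).

[M1] J. Merker, On envelopes of holomorphy of domains with Levi-flat hats and the reflection principle, arXiv:math/0012223 (December 2000).

[M2] J. Merker, On envelopes of holomorphy of domains covered by Levi-flat hats and the reflection principle, *Ann. Inst. Fourier* 52 (2002), 1443–1523; arXiv:math/0403539.

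[MMZ] F. Meylan, N. Mir, D. Zaitsev, Holomorphic extension of smooth CR-mappings between real-analytic and real-algebraic CR-manifolds, *Asian J. Math.* 7 (2003), 493–510.

[Pi] S. Pinchuk, On the analytic continuation of holomorphic mappings, *Mat. Sb.* 98 (1975), 416–435.

[Ru] W. Rudin, *Lectures on the Edge-of-the-Wedge Theorem*, CBMS Regional Conf. Ser. Math. 6, Amer. Math. Soc., 1971.

[Tr] J.-M. Trépreau, Sur le prolongement holomorphe des fonctions CR définies sur une hypersurface réelle de classe $C^2$ dans $\mathbb C^n$, *Invent. Math.* 83 (1986), 583–592.

[Tu] A. E. Tumanov, Extension of CR-functions into a wedge from a manifold of finite type, *Mat. Sb.* 136 (1988), 128–139.
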